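\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\VV}{\mathbb V}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\OO}{\mathrm O}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\Mp}{\mathrm{Mp}}\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Mot}{\mathrm{Mot}}\newcommand{\Hdg}{\mathrm{Hdg}}\newcommand{\res}{\mathrm{res}}
\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\gr}{\mathrm{gr}}\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\curv}{\mathrm{curv}}\newcommand{\ra}{\mathrm a}
\newcommand{\cS}{\mathcal S}\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
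\newcommand{\cP}{\mathcal P}\newcommand{\cM}{\mathcal M}\newcommand{\fm}{\mathfrak m}
\newcommand{\half}{\tfrac12}

\begin{document}

\title{A Manin--Drinfeld Theorem on $\SO(2n+1,2)$: The Saito--Kurokawa Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be a tempered cuspidal representation of $\SO(2n,1)$ with infinitesimal character $(n+\frac12,\dots,\frac32)$. The nontempered parameter $\sigma\boxplus[2]$ contributes Eisenstein classes to the middle cohomology of the Shimura varieties of $\SO(2n+1,2)$. When the root number of $\sigma$ is $+1$, we prove that the residues of all these classes are residues of higher Chow cycles. This yields Beilinson's Hodge conjecture and a Manin--Drinfeld theorem for this part of the cohomology. When the root number is $-1$, the same holds up to one irreducible representation. There is no condition on the ramification.
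\end{abstract}
\maketitle

By the theorem of Manin and Drinfeld, a cuspidal divisor of degree zero on a modular curve is torsion. Equivalently, the Eisenstein classes in $H^1$ are spanned by logarithmic derivatives of modular units. Much of what is known about Beilinson's conjectures and Euler systems is built on these units. Beilinson's Hodge conjecture \cite{Be,Ja} predicts analogues in every dimension: on a smooth variety $Y$ over $\overline\Q$, every Hodge class in $H^{2r-1}(Y,\Q(r))$ should come from the higher Chow group $\CH^r(Y,1)_\Q$.

Harder \cite{Ha} found that on a Siegel threefold this question belongs to the nontempered spectrum. The boundary classes attached to a newform of weight $4$ have the Hecke eigenvalues of its Saito--Kurokawa packet, so Drinfeld's argument does not always separate them from the interior cohomology. Where it does, it only splits a mixed Hodge structure, and in codimension two there is no Abel theorem to turn the splitting into a rational equivalence.

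Qiu \cite{Q} computed the Bessel periods of the cuspidal members of these packets, on the forms of $\SO_5$ of Witt index $2$ and $1$, by transferring the periods to a metaplectic group and applying the inner product formula. Bessel periods come from the Fourier coefficients at anisotropic vectors. We take up the arithmetic question carried by the coefficient at the zero vector. We treat it by the same kind of transfer, and in every rank.

The closest earlier results that we know are the following. Faltings \cite{Fa} studied motivic classes attached to Siegel Eisenstein series, and Ma \cite{Ma1} proved rational equivalences between cusps. On split Siegel threefolds one can push forward Eisenstein symbols from products of modular curves, as in \cite{Le}. Garcia \cite{Ga} and Ma \cite{Ma2} used Borcherds products on special cycles to approach higher Chow groups. To our knowledge, no motivic origin was known for Eisenstein classes induced from cusp forms on a compact Shimura curve, or on $\SO(2n,1)$ with $n\ge2$.\\

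Let $n\geq1$ and let $U$ be a quadratic space over $\Q$ of signature $(2n,1)$. Put $V=\Q e\oplus U\oplus\Q e'$, with $e,e'$ isotropic and $(e,e')=1$. Let $G=\SO(V)$, and let $P=N_P\rtimes(\GL_1\times\SO(U))$ be the stabilizer of $\Q e$. For neat $K\subset G(\A_f)$, the Shimura variety
\[
Y_K=G(\Q)\backslash D\times G(\A_f)/K,\qquad D=\{[w]\in\mathbb P(V_\C):(w,w)=0,\ (w,\bar w)<0\},
\]
has dimension $2n+1$. Write $H^*(Y)=\varinjlim H^*(Y_K,\C)$. An element of $\CH^{n+1}(Y_K,1)$ is represented by a sum $\sum(Z_i,f_i)$, where $Z_i$ is a subvariety of codimension $n$, $f_i\in\C(Z_i)^\times$, and $\sum\mathrm{div}f_i=0$. Its class in $H^{2n+1}(Y)$ is that of the closed current $\sum d^c\log|f_i|^2\,\delta_{Z_i}$. Let $\Mot\subset H^{2n+1}(Y)$ be the $\C$-span of these classes.

Let $\sigma$ be an irreducible cuspidal representation of $\SO(U)_\A$ such that $\sigma_\infty$ is the discrete series with infinitesimal character $(n+\frac12,\dots,\frac32)$ and every $\sigma_p$ is tempered. Let $L(s,\sigma)$ be its standard $L$-function, of degree $2n$. Put
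\[
I(\sigma)=\otimes_p'I_p,\qquad I_p=\Ind_{P(\Q_p)}^{G(\Q_p)}\big(|\cdot|^{1/2}\boxtimes\sigma_p\big)\quad\text{(normalized induction)}.
\]
Each $I_p$ has a unique irreducible quotient $J_p=I_p/I_p^0$. Hence $I(\sigma)$ has a unique maximal submodule $I^0(\sigma)=\sum_pI^0_p\otimes\bigotimes'_{q\ne p}I_q$, with quotient $J(\sigma)=\otimes' J_p$. Restriction to the links of the zero-dimensional cusps gives a $G(\A_f)$-map (Sect.~\ref{ss_bc})
\[
\res:H^{2n+1}(Y)\longrightarrow I(\sigma).
\]
For $n=1$, $Y_K$ is a split or quaternionic Siegel threefold, $\sigma$ corresponds to a newform of weight $4$ and trivial character, and temperedness is Deligne's theorem.

\begin{theorem*}
Let $\sigma$ be as above.
\begin{itemize}
\item[(1)] $\res(\Mot)\supset I^0(\sigma)$.
\item[(2)] If $L(\half,\sigma)\ne0$, then $\res(\Mot)=\res(H^{2n+1}(Y))=I^0(\sigma)$.
\item[(3)] If $L(\half,\sigma)=0$ and $\epsilon(\half,\sigma)=+1$, then $\res(\Mot)=\res(H^{2n+1}(Y))=I(\sigma)$.
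\end{itemize}
\end{theorem*}

Thus a central zero of even order produces additional higher Chow cycles.

Fix $K$ and a finite set $S$ of primes outside which $K$ is hyperspecial and $\sigma$ is unramified. Let $\fm$ be the system of Hecke eigenvalues of $I(\sigma)$ outside $S$. Let $\Sigma$ be the set of cuspidal $\sigma'$ with $\sigma'_v\cong\sigma_v$ for $v=\infty$ and for all primes $v\notin S$. Write $\Hdg$ for the $\C$-span of the Hodge classes in $H^{2n+1}(Y_K,\Q(n+1))$, and $H_!$ for interior cohomology. A subscript $\fm$ denotes the generalized eigenspace at level $K$.

\begin{corollary*}
Suppose that the members of $\Sigma$ are tempered and occur with multiplicity one. If $\epsilon(\half,\sigma)=+1$, then
\[
H^{2n+1}(Y_K)_\fm=H^{2n+1}_!(Y_K)_\fm\oplus\Mot_\fm,\qquad \Hdg_\fm=\Mot_\fm .
\]
In that case, for any smooth compactification $\overline Y_K=Y_K\sqcup\Delta$, the image of $H^{2n+1}(Y_K)_\fm$ in $H_{2n}(\Delta)$ is spanned by cycles on $\Delta$ that are rationally equivalent to zero on $\overline Y_K$. If $\epsilon(\half,\sigma)=-1$, then $\Hdg_\fm/\Mot_\fm$ is a subquotient of $\bigoplus_{\sigma'\in\Sigma}J(\sigma')^K$.
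\end{corollary*}

For $n=1$ there is $\Sigma=\{\sigma\}$ and the hypothesis is automatic. For $n>1$ it is part of what the endoscopic classification and the Ramanujan conjecture assert for generic parameters; the Theorem does not use this classification. When the root number is $-1$, we do not decide whether the last quotient $J(\sigma)$ is motivic. Following \cite{Ha}, one expects this to depend on $L'(\half,\sigma)$.

The proof is by duality. Suppose that a homology class of $Y$ annihilates $\Mot$. Using the modularity of special cycles on a larger Shimura variety, we show in Section~\ref{s_obs} that its theta lift, a $(0,1)$-form on the Siegel space of genus $n+1$, is $\bar\partial$-exact. For a class near the cusps, Section~\ref{s_bd} shows that this lift tends to a coclosed form in the theta lift of $\sigma$ to $\Mp_{2n+2}$. Certain inner products of theta lifts must therefore vanish, and the local doubling integrals of Section~\ref{s_loc} translate this into the Theorem. The root number enters through the signs by which $\sigma$ is extended to $\OO(U)$.

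Several ingredients are borrowed. The passage to a larger variety is the embedding trick of \cite{Bor,YZZ}. The integration by parts is modelled on the pairing of \cite{BF}. The boundary behaviour of Kudla--Millson forms was first analysed in general in \cite{FM}.

\section{Preliminaries}

Put $r=n+1$, $\kappa=r+\frac12$ and $q(v)=\frac12(v,v)$. Let $G'=\Mp_{2r}$, with standard maximal compact subgroup $K'=K'_\infty K'_f$. We write $\omega$ for the Weil representations attached to the standard character of $\A/\Q$, and $\theta(g;\Phi)$ or $\theta(g,h;\Phi)$ for the theta series of a Schwartz function $\Phi$. A Schwartz function with values in forms on $D$ gives a theta series with values in forms on $Y_K$. Set $\int_Y=\mathrm{vol}(K)\int_{Y_K}$ and $d^c=(\partial-\bar\partial)/4\pi i$. The letter $c$ denotes nonzero constants.

Let $Q\subset\Sp_{2r}$ be the parabolic subgroup with Levi factor $\GL_1\times\Sp_{2n}$ for which restriction of Schwartz functions to $v_1=0$ is equivariant. We write $g=\mathbf n\,a\,m\,k$ for the corresponding Iwasawa decomposition. The modulus character of $Q$ is $|a|^{2r}$.

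\subsection{Kudla--Millson forms}

Let $\cL$ be the tautological Hermitian line bundle on $D$. A vector $v\in V_\R$ defines a section $s_v$ of $\cL^{-1}$, with zero locus $D_v$. Set
\[
R(v)=\frac{2|(v,w)|^2}{|(w,\bar w)|},\qquad \nu(v)=e^{-\pi(v,v)-2\pi R(v)},\qquad \gr(v)=\int_1^\infty e^{-2\pi sR(v)}\frac{ds}s .
\]
For $v\ne0$, $\gr(v)$ is Kudla's Green function for $D_v$. The Kudla--Millson form $\varphi(v)$ is a closed $(1,1)$-form, Schwartz in $v$. It satisfies $e^{\pi(v,v)}\varphi(v)=dd^c\gr(v)$ off $D_v$, and $\varphi(0)=-c_1(\cL)$. The form $\varphi_j=\varphi(v_1)\wedge\dots\wedge\varphi(v_j)$ has scalar weight $\kappa$ under the maximal compact subgroup of $\Mp_{2j}(\R)$. See \cite{KM,Ku}.

Let $X$ be the lowering operator of the copy of $\mathfrak{sl}_2$ acting on $v_1$. Differentiating $\gr(\sqrt y\,v)$ in $y$ shows that $X$ can be scaled so that $\omega(X)\varphi=dd^c\nu$. Hence
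\begin{equation}\label{trans}
\omega(X)\varphi_r=d\psi,\qquad \psi:=d^c\big(\nu(v_1)\,\varphi(v_2)\wedge\dots\wedge\varphi(v_r)\big).
\end{equation}

\begin{lemma}\label{l_div}
For every $k\in K'_\infty$, the restriction of $\omega(k)\psi$ to $v_1=0$ is divisible by $c_1(\cL)$.
\end{lemma}
\begin{proof}
By the construction in \cite{KM}, $\varphi(v_i)=cA_i\bar A_i\nu(v_i)$. Here $A_i$ (resp.\ $\bar A_i$) is the sum of the creation operators in the positive coordinates of $v_i$, each tensored with the corresponding $(1,0)$-form (resp.\ $(0,1)$-form). The group $K'_\infty$ acts on $\nu(v_1)\cdots\nu(v_r)$ by a character, and it transforms the $A_i$ and the $\bar A_i$ linearly by constant matrices. So $\omega(k)\psi$ is a linear combination of the forms $d^cN_{il}$, where
\[
N_{il}=\prod_{j\ne i}A_j\prod_{j\ne l}\bar A_j\;\nu(v_1)\cdots\nu(v_r).
\]
On $v_1=0$, the form $N_{11}$ is a multiple of $\varphi_n$, which $d^c$ kills. If exactly one of $i,l$ is $1$, then $N_{il}$ is odd in $v_1$. Otherwise $N_{il}$ has the $d^c$-closed factor $\varphi(v_1)$, which restricts to $-c_1(\cL)$.
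\end{proof}

Identify $D$ with $\{z=x+iy\in U_\C:(y,y)<0\}$ by $w=-q(z)e+z+e'$. Then $N_P\cong U$ acts by translations and $a\in\GL_1$ by $z\mapsto az$. Put $t=\sqrt{-(y,y)}$, so that $\bar y=y/t$ lies on the two-sheeted hyperboloid $\mathbb H$. For a Schwartz function $\Phi$ on $V^j$, local or adelic, set
\[
\Phi_U(u)=\int\Phi(\xi_1e+u_1,\dots,\xi_je+u_j)\,d\xi,\qquad u\in U^j .
\]
At a given point of $D$ we use orthonormal coordinates $u^{0},\dots,u^{2n}$ on $U_\R$ in which $\bar y$ is the $0$-th basis vector, and we put $|u|^2=\sum_j(u^j)^2$.

\begin{lemma}\label{l_bdry}
At such a point,
\begin{gather*}
d^c\nu_U\equiv c\,e^{-\pi|u|^2}dx^0\mod (dx^1,\dots,dx^{2n}),\qquad c_1(\cL)=c\,t^{-2}\sum_{j=0}^{2n}dx^j\wedge dy^j,\\
\varphi_U=c\,e^{-\pi|u|^2}\sum_{j,l=1}^{2n}\Big(u^ju^l-\frac{\delta_{jl}}{4\pi}\Big)dx^j\wedge d\bar y^{\,l}.
\end{gather*}
\end{lemma}
\begin{proof}
For a function $f$ of $y$ there is $d^cf=-\frac1{4\pi}\sum f_j\,dx^j$ and $dd^cf=\frac1{4\pi}\sum f_{jl}\,dx^j\wedge dy^l$. Taking $f=\log t^2$ gives the formula for $c_1(\cL)$.

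Put $b=(u,\bar y)$. Since $R(\xi e+u)=t^{-2}(\xi+(u,x))^2+b^2$, we have
\[
\nu_U=2^{-1/2}\,t\,e^{-\pi(u,u)-2\pi b^2},\qquad \gr_U=t\,\Gamma(b),\quad \Gamma(b)=2^{-1/2}\int_1^\infty e^{-2\pi sb^2}s^{-3/2}ds .
\]
This gives $d^c\nu_U$. The function $t\Gamma(b)$ is homogeneous of degree one in $y$, so its Hessian vanishes in the radial direction. For $j,l\ge1$ and $b\ne0$ the Hessian is $t^{-1}\big(\Gamma''u^ju^l+(b\Gamma'-\Gamma)\delta_{jl}\big)$. Integration by parts gives $b\Gamma'-\Gamma=-\sqrt2e^{-2\pi b^2}$, whence $\Gamma''=4\pi\sqrt2e^{-2\pi b^2}$. The case $b=0$ follows by continuity.
\end{proof}

\subsection{Special cycles}\label{ss_sc}

We use the arithmetic Chow rings $\widehat\CH{}^*$, with rational coefficients, of smooth quasi-projective complex varieties \cite[Thms.~3.3.5, 4.2.3, 4.4.3]{GSo}. They are contravariant and carry a multiplicative curvature map $\curv$. There is an exact sequence
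\begin{equation}\label{gs}
\CH^r(Y_K,1)_\Q\longrightarrow\widetilde A^{r-1,r-1}(Y_K)\xrightarrow{\ \ra\ }\widehat\CH{}^r(Y_K)\longrightarrow\CH^r(Y_K)_\Q\longrightarrow0 .
\end{equation}
Here $\widetilde A$ denotes smooth real forms modulo $\mathrm{im}\,\partial+\mathrm{im}\,\bar\partial$, and the first map sends $\sum(Z_i,f_i)$ to the class of $-\sum\log|f_i|^2\delta_{Z_i}$. Moreover $\curv(\ra(f))=dd^cf$ and $\ra(f)\cdot x=\ra(f\wedge\curv(x))$.

Let $Z(T,\phi)\in\CH^j(Y_K)_\C$, for $\phi\in\cS(V^j_{\A_f})^K$, be Kudla's special cycles. A tuple $v$ with $q(v)=T$ contributes only if it spans a positive definite space, and it then contributes $D_v\cdot c_1(\cL^{-1})^{j-\mathrm{rk}\,T}$. We need two facts, valid for rational quadratic spaces of any signature $(*,2)$.
\begin{itemize}
\item[(Z1)] $\prod_{i=1}^rZ(b_i,\phi_i)=\sum_TZ(T,\otimes_i\phi_i)$, where $T$ runs over the matrices with diagonal $(b_1,\dots,b_r)$ \cite{YZZ}.
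\item[(Z2)] For any linear form $\ell$ on $\CH^r(Y_K)_\C$, the series $\sum_T\ell(Z(T,\phi))e^{2\pi i\,\mathrm{tr}\,T\tau}$ converges. It defines a $G'(\A_f)$-equivariant map from Schwartz functions to holomorphic automorphic forms of weight $\frac12\dim V$ \cite{YZZ,BW}.
\end{itemize}

For $b\in\Q$ and $\Q$-valued $\phi\in\cS(V_{\A_f})^K$, define $\widehat Z(b,\phi)\in\widehat\CH{}^1(Y_K)$ as follows. On $D\times\{h\}$ take
\[
\sum_{v\ne0,\ q(v)=b}\phi(h^{-1}v)\,(D_v,\gr(v)),
\]
and add $\phi(0)\widehat c_1(\cL^{-1})$ when $b=0$. This class lifts $Z(b,\phi)$. Its curvature is the coefficient of $e^{2\pi ib\tau}$ in $\theta(\tau;\varphi\otimes\phi)$ on the line $\mathrm{Im}\,\tau=1$.

Let $W$ be a positive definite space over $\Q$, and let $i:Y\to Y^W$ be the map to the tower of Shimura varieties of $\SO(V\oplus W)$.

\begin{lemma}\label{l_pull}
For $\Q$-valued $\phi$ and $\phi_W$, there is a locally constant function $f$ with
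\[
i^*\widehat Z(b,\phi\otimes\phi_W)=\sum_{w\in W}\phi_W(w)\,\widehat Z(b-q(w),\phi)+\ra(f).
\]
All but finitely many terms are of the form $\ra(f_w)$, and $\sum f_w$ converges absolutely in $C^\infty$.
\end{lemma}
\begin{proof}
Regard both sides as equivariant Hermitian line bundles on $D$. If $v\ne0$, then $(D_{v+w},\gr(v+w))$ restricts to $(D_v,\gr(v))$. If $v=0$ and $w\neq 0$, the section $s_w$ identifies $\mathcal O(D_w)$ with $\cL^{-1}$, equivariantly for $G(\Q)$. The ratio of the two metrics is a smooth function of $R(w)$, so it is constant on $D\subset D_w$. For $q(v)<0$ the locus $D_v$ is empty and $R(v)\ge2|q(v)|$, which gives the last assertion.
\end{proof}

\subsection{Boundary classes}\label{ss_bc}

Write $\Lambda^j=\Lambda^j\C^{2n}$. Let $\cH\subset\Lambda^n\otimes\Lambda^n$ be the irreducible $\OO(2n)$-submodule of highest weight $(2,\dots,2)$; it occurs once. We view its elements as $2n$-forms of degree $n$ in $dx^1,\dots,dx^{2n}$ and degree $n$ in $d\bar y$. The discrete series $\sigma_\infty$ has lowest $K$-type $\cH$. By Blattner's formula, $\cH$ occurs once and every $K$-type has highest weight $(a_1,\dots,a_n)$ with all $a_i\ge2$. Every weight of $\Lambda^r\otimes\Lambda^j\cong\Lambda^{n-1}\otimes\Lambda^j\otimes\det$ has $\sum|a_i|<2n$. Therefore:
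\begin{equation}\label{ktypes}
\text{no $K$-type of $\sigma_\infty$ occurs in $\Lambda^r\otimes\Lambda^j$, and only $\cH$ occurs in $\Lambda^n\otimes\Lambda^n$.}
\end{equation}
In particular $\sum_{j\ge1}dx^j\wedge d\bar y^j\wedge\alpha=0$ for $\alpha\in\cH$. Define a polynomial $P_\alpha$ on $(\R^{2n})^n$ by
\[
\alpha\wedge\prod_{i=1}^n\Big(\sum_{j,l\ge1}u_i^ju_i^l\,dx^j\wedge d\bar y^{\,l}\Big)=P_\alpha(u_1,\dots,u_n)\prod_{j=1}^{2n}dx^j\wedge d\bar y^j .
\]
The tensors $(u_1\wedge\dots\wedge u_n)^{\otimes2}$, for complex $u_i$, include a highest weight vector of $\cH$. So $\alpha\mapsto P_\alpha$ is injective. Each $P_\alpha$ is pluriharmonic, because $\cH$ does not occur in degree less than $2n$. Lemma~\ref{l_bdry} now gives, for $\alpha\in\cH$,
\begin{equation}\label{wedge}
\begin{gathered}
c_1(\cL)\wedge dt\wedge\alpha=0,\qquad \psi_U\wedge dt\wedge\alpha=c\,P_\alpha(u_2,\dots,u_r)e^{-\pi|u|^2}\,dt\,dx\,d\bar y,\\
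(\varphi_n)_U\wedge\alpha=c\,P_\alpha(u_1,\dots,u_n)e^{-\pi|u|^2}\prod_{j\geq 1} dx^j\wedge d\bar y^j .
\end{gathered}
\end{equation}

Identify $\sigma_f$ with $(\sigma\otimes\cH)^{\OO(2n)}$. An element of this space is a translation invariant $2n$-form on $U_\R\times\mathbb H\times\SO(U)(\A_f)$, invariant under $\{\pm1\}\times\SO(U)(\Q)$. It is closed by \eqref{ktypes}, and $z\mapsto az$ multiplies it by $|a|^n$. In this way an element $\alpha$ of
\[
I^-(\sigma)=\Ind_{P(\A_f)}^{G(\A_f)}\big(|\cdot|^{-1/2}\boxtimes\sigma_f\big)
\]
is a closed $P(\Q)$-invariant form on $D\times G(\A_f)$. Since $\sigma_f$ is self-dual, we identify $I(\sigma)$ with the contragredient of $I^-(\sigma)$.

Fix a maximal compact subgroup $K_f\supset\GL_1(\widehat\Z)$ with $G(\A_f)=P(\A_f)K_f$, and extend $t$ to the $P(\Q)$-invariant function $t(z)|a(h)|_f$. Let $\rho$ be a smooth increasing function that is $0$ on $(0,1]$ and $1$ on $[2,\infty)$. For $s\ge1$ put
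\[
\gamma_{\alpha,s}=\sum_{h_0\in P(\Q)\backslash G(\Q)}h_0^*\big(d\rho(t/s)\wedge\alpha\big).
\]
This pseudo-Eisenstein series is a rapidly decreasing closed $(2n+1)$-form \cite[II.1.10]{MW}. Rapidly decreasing forms compute $H_c^*$ \cite[Thm.~5.2]{Bo}. Changing $s$ or $K_f$ changes $\gamma_{\alpha,s}$ by the differential of another pseudo-Eisenstein series. So we get a $G(\A_f)$-map $I^-(\sigma)\to H^{2n+1}_c(Y)$, and $\res$ is its transpose:
\[
\langle\alpha,\res\,\Omega\rangle=\int_Y\Omega\cup[\gamma_{\alpha,s}].
\]
Up to sign, this is the integral of $\Omega\wedge\alpha$ over the link $t=\mathrm{const}$.

\subsection{Theta lifts of $\sigma$}\label{ss_tl}

There is $\OO(U)=\SO(U)\times\{\pm1\}$. At each place exactly one of the two extensions of $\sigma_v$ to $\OO(U_v)$ has a nonzero theta lift to $\Mp_{2n}$ \cite{AB,GSa}. Let $\delta_v^+$ be its value at $-1$. We use Howe duality at all places \cite{Ho,GT}.

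\begin{lemma}\label{l_sign}
There is $\delta_\infty^+=1$ and $\prod_p\delta_p^+=\epsilon(\half,\sigma)$.
\end{lemma}
\begin{proof}
In the extension of $\sigma_\infty$ with sign $-1$, the $\OO(2n)\times\OO(1)$-type $\cH\boxtimes\mathrm{sgn}$ has the minimal degree $2n+1$. This type requires $n+1$ vectors, so it does not occur among the joint harmonics for $\Mp_{2n}$. By \cite{Ho}, that extension has no lift. So $\delta^+_\infty=1$.

By \cite[Thm.~1.4]{GSa}, $\delta_p^+=\epsilon(U_p)\epsilon(\half,\sigma_p)$, where $\epsilon(U_v)$ is the invariant of the even Clifford algebra. Both $\epsilon(U_\infty)$ and $\epsilon(\half,\sigma_\infty)=\prod_{j=2}^{n+1}(-1)^j$ equal $1$ exactly when $n\equiv0,1\bmod4$. Now use $\prod_v\epsilon(U_v)=1$.
\end{proof}

Let $\delta=(\delta_p)$ be signs, almost all $1$, with $\prod\delta_p=1$. Let $\sigma^\delta$ be the automorphic extension of $\sigma$ to $\OO(U)_\A$ with sign $\delta_p$ at $p$ and sign $1$ at $\infty$. Let $\Theta_j(\delta)$ be its global theta lift to $\Mp_{2j}$. A finite-adelic Schwartz function has \emph{parity} $\delta$ if the element $-1$ at $p$ acts on it by $\delta_p$ for all $p$. For $\phi'\in\cS(U^r_{\A_f})$ of parity $\delta$ and $\alpha'\in\sigma_f$, viewed as an $\cH$-valued cusp form, put
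\[
\vartheta(\phi',\alpha')(g)=\int_{[\SO(U)]}\theta\big(g,h;P_{\alpha'(h)}(u_2,\dots,u_r)e^{-\pi|u|^2}\otimes\phi'\big)dh\ \in\ \Theta_r(\delta).
\]
Define $\vartheta_n(\phi',\alpha')\in\Theta_n(\delta)$ in the same way, using $P_{\alpha'(h)}(u_1,\dots,u_n)$.

\begin{proposition}\label{p_theta}
\begin{itemize}
\item[(i)] $\Theta_n(\delta)$ is cuspidal. It is nonzero if and only if $\delta=\delta^+$ and $L(\half,\sigma)\ne0$, and then $\vartheta_n\neq0$.
\item[(ii)] For $\beta\in\Theta_r(\delta)$, the only proper constant term that can be nonzero is $\beta_Q$. For $a>0$ there is $\beta_Q(amk)=a^{r-1/2}\beta_Q(mk)$, and $m\mapsto\beta_Q(mk)$ lies in $\Theta_n(\delta)$. Hence $\beta$ is square-integrable.
\item[(iii)] Suppose that every $\sigma_p^{\delta}$ has a nonzero local lift $\theta_p:\cS(U_p^r)\otimes\sigma_p^\delta\to\theta(\sigma_p^\delta)$ to $\Mp_{2r}$. Then, for decomposable data,
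\[
\big(\vartheta(\phi,\alpha),\vartheta(\phi',\alpha')\big)=c\prod_p\big(\theta_p(\phi_p\otimes\alpha_p),\theta_p(\phi'_p\otimes\alpha'_p)\big).
\]
\item[(iv)] For $\beta=\vartheta(\phi',\alpha')$, the form $\overline X\beta$ has no component of scalar weight $\kappa$.
\end{itemize}
\end{proposition}
\begin{proof}
An unramified representation with a nonzero lift to $\Mp_{2j}$, $j<n$, has $p^{1/2}$ among its Satake eigenvalues. As $\sigma$ is tempered, $\Theta_j(\delta)=0$ for $j<n$. The tower property \cite{Ra} now gives (ii) and the cuspidality in (i).

For lifts from an orthogonal group whose earlier lifts vanish, the inner product formula gives the following criterion (\cite{Ya} for $j=n$, \cite[Thm.~1.3]{GQT} for $j=r$): $\Theta_j(\delta)\ne0$ if and only if all local lifts are nonzero and $L(j-n+\frac12,\sigma)\ne0$. This gives the criterion in (i). Since $L(\frac32,\sigma)\ne0$, it also gives $\Theta_r(\delta)\ne0$ in (iii) when $\Theta_n(\delta)=0$. When $\Theta_n(\delta)\ne0$, the tower property gives $\Theta_r(\delta)\ne0$.

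A nonzero square-integrable lift is irreducible by Howe duality, and the global lifting map is then the tensor product of the local ones. The type $\cH\boxtimes1$ has minimal degree in $\sigma^\delta_\infty$. By \cite[Lemmas 3.3, 4.1]{Ho}, the joint harmonics of this type form an irreducible module for the two maximal compact subgroups, and they inject into $\sigma_\infty^\delta\otimes\theta(\sigma_\infty^\delta)$. They contain the $P_\alpha$. So the archimedean vectors used in $\vartheta_n$ and $\vartheta$ have nonzero image. This completes (i) and (iii).

In the Fock model, $\overline X$ sends $P_\alpha$ to a multiple of $\sum_{j\ge1}(u_1^j)^2P_\alpha$, a polynomial of type $\cH$ in the positive variables. The Gaussian has weight $\kappa-2$. So polynomials in these variables of scalar weight $\kappa$ are combinations of products of two $r\times r$ minors. They form a quotient of $\Lambda^r\otimes\Lambda^r$, and (iv) follows from \eqref{ktypes}.
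\end{proof}

\section{Classes Orthogonal to Higher Chow Cycles}\label{s_obs}

For a function $F$ of scalar weight on $G'(\A)$, we write $F(\tau)$ for the associated function on the Siegel upper half space.

\begin{proposition}\label{p_obs}
Let $\gamma$ be a rapidly decreasing closed $(2n+1)$-form on some $Y_K$ whose class in $H_c^{2n+1}(Y)$ annihilates $\Mot$. There is a $G'(\A_f)$-equivariant linear map $\phi\mapsto F(\cdot\,;\phi)$, from $\cS(V^r_{\A_f})$ to smooth functions of weight $\kappa$ on $\Sp_{2r}(\Q)\backslash G'(\A)$, with the following properties.
\begin{itemize}
\item[(a)] $XF(g;\phi)=\int_Y\theta(g;\psi\otimes\phi)\wedge\gamma$.
\item[(b)] $F(\tau;\phi)\ll(1+\mathrm{tr}\,(\mathrm{Im}\,\tau)^{-1})^M$ for some $M$.
\item[(c)] $F(\tau;\phi)$ has a limit as $\mathrm{Im}\,\tau_{11}\to\infty$. The limit depends only on $(\tau_{ij})_{i,j\ge2}$ and on $\phi|_{v_1=0}$.
\end{itemize}
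\end{proposition}
\begin{proof}
Write $\gamma=\gamma_c+d\varpi$ with $\gamma_c$ compactly supported and $\varpi$ rapidly decreasing. By \eqref{trans} and Stokes' formula, $\int_Y\theta(g;\varphi_r\otimes\phi)\wedge\varpi$ satisfies (a) for $d\varpi$. It satisfies (b) and (c) by the usual majorization of theta series, the terms with $v_1\neq0$ tending to zero. So we may assume that $\gamma$ has compact support.

(1) \emph{Two functionals.} For $f\in\widetilde A^{r-1,r-1}(Y_K)$, at any level, set
\[
\lambda(\ra(f))=\int_Yd^cf\wedge\gamma .
\]
The operator $d^c$ sends $\mathrm{im}\,\partial+\mathrm{im}\,\bar\partial$ to exact currents. If $\ra(f)=0$, then the class of $d^cf$ lies in $\Mot$ by \eqref{gs}. So $\lambda$ is well defined. Extend it to a $\Q$-linear map $\lambda:\varinjlim\widehat\CH{}^r(Y_K)\to\C$.

Take $W$ positive definite of dimension $4r$. Then $H^{2r-1}(Y^W)=0$. Indeed, the Baily--Borel boundary has dimension at most one, so this group is intersection cohomology, and it is computed by the discrete spectrum \cite{Lo,BC}. By \cite{VZ}, unitary representations of $\SO(d,2)$ have no cohomology in odd degrees below $d/2$. Hence
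\[
\mu(df)=\int_Yi^*f\wedge\gamma
\]
is a well-defined functional on the exact $2r$-forms of the tower $Y^W$. Extend it linearly to all closed $2r$-forms. At each level the exact forms are closed and of finite codimension among closed forms. By the open mapping theorem, $\mu$ is therefore continuous for the $C^\infty$ topology at each level.

The map $\lambda\circ i^*-\mu\circ\curv$ vanishes on the image of $\ra$. By \eqref{gs}, it descends to a linear form $\ell$ on $\varinjlim\CH^r(Y^W_K)_\C$.

(2) \emph{An automorphic function for $V\oplus W$.} For $\Phi\in\cS((V\oplus W)^r_{\A_f})$ put
\[
F^W(\tau;\Phi)=\sum_T\ell(Z(T,\Phi))e^{2\pi i\,\mathrm{tr}\,T\tau}+\mu\big(\theta(\tau;\varphi_r\otimes\Phi)\big).
\]
By (Z2), this defines an equivariant map to automorphic functions of weight $\kappa+2r$. Both summands satisfy (b) and (c). For the first, note that only tuples with first vector $0$ contribute to $Z(T,\Phi)$ when $T_{11}=0$.

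The operator $X$ kills the first summand. On $D$, the form $\psi$ for $V\oplus W$ restricts to the product of $\psi$ and the Gaussian of $W^r$. Let $\theta_W(g;\phi_W)$ be the holomorphic theta series of $W$. Then \eqref{trans} gives
\begin{equation}\label{XFW}
XF^W(g;\phi\otimes\phi_W)=\theta_W(g;\phi_W)\int_Y\theta(g;\psi\otimes\phi)\wedge\gamma .
\end{equation}

(3) \emph{Factorization.} We claim that, for all $\phi$ and all $\phi_1,\phi_2\in\cS(W^r_{\A_f})$,
\begin{equation}\label{cross}
F^W(g;\phi\otimes\phi_1)\,\theta_W(g;\phi_2)=F^W(g;\phi\otimes\phi_2)\,\theta_W(g;\phi_1).
\end{equation}
The subgroup $\Sp_{2r}(\Q)G'(\A_f)$ is dense in $G'(\A)$. By equivariance, it suffices to treat $g=1$ for all Schwartz functions. By linearity, we may suppose that $\phi,\phi_1,\phi_2$ are $\Q$-valued and are products of functions of one vector; write $\phi=\otimes_j\phi^{(j)}$.

Restrict to diagonal $\tau$ with $\mathrm{Im}\,\tau=1_r$. By (Z1) and the definition of $\ell$, the coefficient of $e^{2\pi i\sum b_j\tau_{jj}}$ in $F^W(\tau;\otimes_j\Phi^{(j)})$ is
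\[
\ell\Big(\prod_jZ(b_j,\Phi^{(j)})\Big)+\mu\Big(\prod_j\curv\,\widehat Z(b_j,\Phi^{(j)})\Big)=\lambda\Big(\prod_ji^*\widehat Z(b_j,\Phi^{(j)})\Big).
\]
Now $\lambda(\ra(f)\cdot x)=\int_Yd^cf\wedge\curv(x)\wedge\gamma$ is continuous in the function $f$, and it vanishes for locally constant $f$. So Lemma~\ref{l_pull} shows that the corresponding coefficient of the left side of \eqref{cross} is the absolutely convergent sum
\[
\sum_{w,w'\in W^r}\phi_1(w)\phi_2(w')\,\lambda\Big(\prod_j\widehat Z\big(b_j-q(w_j)-q(w'_j),\phi^{(j)}\big)\Big).
\]
It is symmetric in $\phi_1,\phi_2$, which proves \eqref{cross}.

(4) \emph{Division.} Choose an even lattice $L\subset W$ whose minimum is so large that its theta series differs from $1$ by at most $\frac12$ on Siegel's fundamental domain. Let $\phi_j$ run over the characteristic functions of the cosets in $(L^*/L)^r$. The function $\det(\mathrm{Im}\,\tau)^{2r}\sum_j|\theta_W(\tau;\phi_j)|^2$ is $\Sp_{2r}(\Z)$-invariant, and $\det\mathrm{Im}\,\tau$ is maximal in its orbit on the fundamental domain. Hence $\sum_j|\theta_W(\tau;\phi_j)|^2\ge\frac14$ for all $\tau$. By \eqref{cross}, there is a unique $F$ with
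\[
F^W(g;\phi\otimes\phi_W)=F(g;\phi)\,\theta_W(g;\phi_W)\quad\text{for all }\phi_W .
\]
It is smooth, automorphic and equivariant, and \eqref{XFW} gives (a). Properties (b) and (c) follow from those of $F^W$ and the formula
\[
F(\tau;\phi)=\sum_jF^W(\tau;\phi\otimes\phi_j)\overline{\theta_W(\tau;\phi_j)}\Big/\sum_j|\theta_W(\tau;\phi_j)|^2.\qedhere
\]
\end{proof}

\section{Theta Series at the Boundary}\label{s_bd}

\subsection{A majorant}

Put $\hgt(g)=\max_{g_0\in\Sp_{2r}(\Q)}|a(g_0g)|$, and define $\hgt(m)$ on $\Mp_{2n}(\A)$ likewise. These functions are bounded below. Since the modulus character of $Q$ is $|a|^{2r}$, the function $\hgt^{r-1/2}$ is square-integrable. For $f$ on $Q(\Q)N_Q(\A)\backslash G'(\A)$ write $E(f)(g)=\sum_{g_0\in Q(\Q)\backslash\Sp_{2r}(\Q)}f(g_0g)$.

\begin{lemma}\label{l_ht}
Suppose that $|f(amk)|\le C_N|a|^{r-1/2}\min(1,|a|)^N\hgt(m)^{-N}$ for all $N$. Remove from $E(f)(g)$ one term with $|a(g_0g)|=\hgt(g)$. The sum of the absolute values of the other terms is $O(\hgt(g)^{-N})$ for all $N$. In particular $E(|f|)\ll\hgt^{r-1/2}$, with a constant depending only on the $C_N$.
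\end{lemma}
\begin{proof}
The element $g$ defines a unimodular symplectic lattice in $\R^{2r}$. The terms correspond to its primitive vectors $\pm w$, with $|a|=\|w\|^{-1}$ and with $m$ given by the lattice $w^\perp/w$. Let $w_1$ be a shortest vector, so that $\|w_1\|=\hgt(g)^{-1}$, and let $w\ne\pm w_1$. If $w$ is not orthogonal to $w_1$, then $\|w\|\ge\hgt(g)$. If it is, then $w_1$ gives a nonzero vector of $w^\perp/w$, so $\hgt(m)\ge\hgt(g)$. In both cases the term is $\ll\hgt(g)^{r-N}\min(1,\|w\|^{-1})^{N}$ for every $N$. A ball of radius $B$ contains $O((1+B\,\hgt(g))^{2r})$ lattice points, and the lemma follows.
\end{proof}

\subsection{The limit at the cusp}

Fix $\delta$ as in Section~\ref{ss_tl}. For $\alpha\in I^-(\sigma)$ and $\phi\in\cS(V^r_{\A_f})$ of parity $\delta$, put
\[
\eta_s(\alpha,\phi)=\int_Y\theta(\,\cdot\,;\psi\otimes\phi)\wedge\gamma_{\alpha,s},\qquad
\eta(\alpha,\phi)=\int_{K_f}\vartheta\big((\omega(k)\phi)_U,\alpha(k)\big)dk .
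\]

\begin{proposition}\label{p_lim}
There is $\eta_s(\alpha,\phi)\ll\hgt^{r-1/2}$ uniformly in $s\ge1$, and $\eta_s(\alpha,\phi)\to c\,\eta(\alpha,\phi)$ pointwise as $s\to\infty$. Hence the convergence holds in $L^2$.
\end{proposition}
\begin{proof}
Unfold $\gamma_{\alpha,s}$ and expand $\alpha$ in a basis of $\cH$. Then $\eta_s$ becomes a finite sum of integrals
\begin{equation}\label{unf}
\int_0^\infty\int_{[\SO(U)]}t^{-r}\,\theta_P(g,a_th;\Phi)\,f(h)\,dh\,d\rho(t/s).
\end{equation}
Here $\theta_P$ is the constant term along $N_P$, $a_t$ is the element $t\in\GL_1(\R)$, and $f\in\sigma$. The finite part of $\Phi$ has parity $\delta$. Its infinite part is the value of $\psi\wedge dt\wedge\alpha_0$ at the base point, for some $\alpha_0\in\cH$. By Lemma~\ref{l_div} and \eqref{wedge},
\begin{equation}\label{vanish}
(\omega(k)\Phi)|_{v_1=0}=0\qquad(k\in K').
\end{equation}

Pass to the mixed model by Fourier transform in the $e$-coordinates. This gives $\widehat\Phi(u;w)$ on $U^r_\A\times\A^{2r}$. The group $G'$ acts on $u$ by the Weil representation and on $w$ by right translation, and $a_t$ acts by $t^r\widehat\Phi(u;tw)$. Let $w_0$ span the line fixed by $Q$. At multiples of $w_0$, the group $N_P$ acts by a character that is trivial only if $u_1=0$. Therefore
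\[
t^{-r}\theta_P(g,a_th;\Phi)=\theta(g,h;\Phi_U)+\sum_{g_0\in Q(\Q)\backslash\Sp_{2r}(\Q)}\ \sum_{b\in\Q^\times}\sum_{u\in U^n}\big(\omega(g_0g,h)\Phi\big)^\wedge\big((0,u);btw_0\big).
\]
By \eqref{wedge}, the first terms contribute $c\,\eta(\alpha,\phi)$ in total. The second term contributes $\int E(f_t)\,d\rho(t/s)$ to \eqref{unf}, where, up to a unitary character of $a$,
\begin{gather*}
f_t(amk)=|a|^{r-1/2}\sum_{b\in\Q^\times}\Psi(bt/a;m,k),\\
\Psi(b;m,k)=\int_{[\SO(U)]}f(h)\sum_{u\in U^n}\big(\omega(mk,h)\Phi\big)^\wedge\big((0,u);bw_0\big)dh .
\end{gather*}
Since $\Phi$ is $K'$-finite, $\Psi$ is a finite sum of products of a Schwartz function of $b\in\A$, a cusp form of $m$ in $\Theta_n(\delta)$, and a continuous function of $k$. By Fourier inversion and \eqref{vanish}, $\int_\A\Psi\,db=0$. Poisson summation then shows that $\sum_{b\ne0}\Psi(bx)$ stays bounded as $|x|\to0$. So
\[
f_t(amk)\ll_N|a|^{r-1/2}\min(1,|a|/t)^N\,\hgt(m)^{-N}.
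\]
By Lemma~\ref{l_ht}, $E(f_t)\ll\hgt^{r-1/2}$ uniformly in $t\ge1$. By dominated convergence, $E(f_t)\to0$ pointwise as $t\to\infty$.
\end{proof}

\subsection{Vanishing of inner products}

Let $\VV=V\oplus U^-$, where $U^-$ is $U$ with the opposite form. It is split of dimension $4r$, and $\cS(\VV_p^j)=\cS(V_p^j)\otimes\overline{\cS(U_p^j)}$. Let $R_j$ be the $\OO(\VV_p)$-module of $\Sp_{2j}(\Q_p)$-coinvariants of this space. Define
\[
\Lambda_p:\cS(\VV_p^r)\to R_n,\qquad\Lambda_p(\Phi)=\int_{K'_p}\big[(\omega(k)\Phi)|_{v_1=0}\big]dk .
\]
The integrand, as a function on $\Sp_{2r}(\Q_p)$, transforms under $Q$ by $|a|^{2r}$. So $\Lambda_p$ factors through an $\OO(\VV_p)$-map $R_r\to R_n$. For $\phi,\phi'$ of parity $\delta$ and $\alpha'\in\sigma_f$ put
\[
\cP(\alpha;\phi\otimes\overline{\phi'},\alpha')=\big(\eta(\alpha,\phi),\vartheta(\phi',\alpha')\big),
\]
and extend linearly to the sums $\Phi$ of such tensors.

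\begin{proposition}\label{p_van}
Suppose that $\alpha\in I^-(\sigma)$ annihilates $\res(\Mot)$. Then $\cP(\alpha;\Phi,\alpha')=0$ in each of the following cases:
\begin{itemize}
\item[(i)] $\Theta_n(\delta)=0$;
\item[(ii)] $\Phi=\Phi_p\otimes\Phi^p$ and $\Lambda_p(\Phi_p)=0$ for some $p$.
\end{itemize}
\end{proposition}
\begin{proof}
Fix $s$, and let $F$ be given by Proposition~\ref{p_obs} for $\gamma_{\alpha,s}$, so that $XF=\eta_s$. Let $\beta=\vartheta(\phi',\alpha')$. For $T\ge1$ put $\rho_T(g)=\rho(|a(g)|/T)$ and $\beta^T=\beta-E(\rho_T\beta_Q)$.

By Proposition~\ref{p_theta}(ii), $\beta-\beta_Q$ is rapidly decreasing on a Siegel set \cite[I.2.12]{MW}. So Lemma~\ref{l_ht} shows that $\beta^T$ is rapidly decreasing, and that $\beta^T\ll\hgt^{r-1/2}$ uniformly in $T$. Hence $\beta^T\to\beta$ in $L^2$. The function
\[
\overline X\beta^T=(\overline X\beta)^T-E\big((\overline X\rho_T)\beta_Q\big)
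\]
is rapidly decreasing as well. Truncation commutes with $K'_\infty$, so $(\overline X\beta)^T$ is orthogonal to $F$ by Proposition~\ref{p_theta}(iv). Both $F$ and $XF$ have moderate growth. Integrating by parts and unfolding, we get
\[
(\eta_s,\beta^T)=-(F,\overline X\beta^T)=\int_{Q(\Q)\backslash G'(\A)}F\cdot\overline{(\overline X\rho_T)\beta_Q}\,dg .
\]

Take $a\in\R_{>0}$ in the Iwasawa decomposition. Then $\overline X\rho_T$ is the product of $(a/T)\rho'(a/T)$ and a function of $k_\infty$. By (b), $a^{-\kappa}F(\mathbf namk;\phi)$ is bounded by a power of $\hgt(m)$ for $a\ge1$. By (c), as $a\to\infty$ it tends to the product of a character of $k_\infty$ and $F_0\big(m;(\omega(k_f)\phi)|_{v_1=0}\big)$, where $F_0$ is $\Mp_{2n}(\A_f)$-equivariant. The powers of $a$ cancel, since $\kappa+(r-\frac12)-2r=0$. Letting $T\to\infty$, we obtain
\[
(\eta_s,\beta)=\int_{K'}\chi(k_\infty)\int_{[\Sp_{2n}]}F_0\big(m;(\omega(k_f)\phi)|_{v_1=0}\big)\,\overline{\beta_Q(mk)}\,dm\,dk
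\]
for a continuous function $\chi$. In case (i) this is zero, because $\beta_Q=0$.

In general, $\beta_Q(mk)$ depends on $\phi'$ only through $(\omega(k_f)\phi')|_{u_1=0}$, and it does so $\Mp_{2n}(\A_f)$-equivariantly. As a function of $\Phi=\phi\otimes\overline{\phi'}$, the right side is therefore
\[
\int_{K'_f}\ell_s\big((\omega(k)\Phi)|_{v_1=0}\big)dk
\]
for an $\Sp_{2n}(\A_f)$-invariant functional $\ell_s$ on $\cS(\VV^n_{\A_f})$. It vanishes in case (ii). Finally let $s\to\infty$ and apply Proposition~\ref{p_lim}.
\end{proof}

\section{Local Doubling Integrals}\label{s_loc}

In this section everything is over $\Q_p$. Let $\pi$ be either extension of $\sigma_p$ to $\OO(U)$. Put $I(s)=\Ind^{\OO(V)}(|\cdot|^s\boxtimes\bar\pi)$, induced from the stabilizer of $\Q_pe$. Since $\OO(V)=G\times\{\pm1\}$, the module $I(\half)$ is an extension of $I_p$ with the same submodules.

\subsection{The degenerate principal series}

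Let $\mathbf I(s)$ be the representation of $\OO(\VV)$ induced from $|\det|^s$ on the stabilizer of the Lagrangian $\mathbb L=\Q_pe\oplus U^\Delta$. By \cite{Ra}, the map $\Phi\mapsto f_\Phi$, with $f_\Phi(\mathbf g)=\int_{\mathbb L^r}\omega(\mathbf g)\Phi$, identifies $R_r$ with a submodule of $\mathbf I(\half)$. We use the following facts.
\begin{itemize}
\item[(D1)] \cite[Sect.~5]{GQT} The module $B=R_r\cap(R_r\otimes\det)$ is the unique irreducible submodule of $\mathbf I(\half)$. There is $R_r/B\cong R_n$ and $\mathbf I(\half)/B\cong R_n\oplus(R_n\otimes\det)$. The modules $B$, $R_n$, $R_n\otimes\det$ are irreducible and pairwise non-isomorphic. Dually, $B$ is the unique irreducible quotient of $\mathbf I(-\half)$.
\item[(D2)] \cite{Ya} The standard intertwining operator, divided by $\prod_{j=0}^{n}\zeta_p(2s-2j)$, is an entire family $\cM(s):\mathbf I(s)\to\mathbf I(-s)$.
\end{itemize}
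By (D1), $\Lambda_p$ kills $B$, and the image of $\cM(-\half)$ lies in $B$. The Gindikin--Karpelevich formula gives
\[
\cM(-s)\cM(s)=C(s):=\prod_{j=1}^r\zeta_p(2j-1+2s)^{-1}\zeta_p(2j-1-2s)^{-1},
\]
and $C(s)$ has a simple zero at $s=\half$.

Define an $\OO(V)$-equivariant and $\OO(U)$-invariant map
\[
Z_s:\mathbf I(s)\otimes\bar\pi\to I(s),\qquad Z_s(f\otimes v)(g)=\int_{\OO(U)}f(g,h)\,\bar\pi(h)v\,dh .
\]
This is a doubling integral for $\OO(U)$ at the point $s+\frac12$. As $\pi$ is tempered, it converges absolutely and is holomorphic for $\mathrm{Re}\,s>-1$ \cite[Sect.~7]{Ya}.

\begin{proposition}\label{p_loc}
\begin{itemize}
\item[(i)] For both choices of $\pi$, there is $Z_{1/2}(B\otimes\bar\pi)\supset I_p^0$.
\item[(ii)] If $\pi(-1)=\delta_p^+$, then $Z_{1/2}(R_r\otimes\bar\pi)=I_p$.
\end{itemize}
\end{proposition}
\begin{proof}
The orbits of $\OO(V)\times\OO(U)$ on the Lagrangians $L\subset\VV$ are indexed by $j=\dim(L\cap U^-)$. The sections supported on the open orbit $j=0$ form $\Ind^{\OO(V)}\big(|\cdot|^s\boxtimes C_c^\infty(\OO(U))\big)$. So $Z_s$ is onto, and it has a linear right inverse $\iota_s$ that is holomorphic in $s$. The subquotient belonging to $j>0$ is induced, as an $\OO(U)$-module, from a parabolic subgroup whose factor $\GL_j$ acts by $|\det|^{s+\mathrm{const}}$. Its tensor product with $\bar\pi$ has no coinvariants for generic $s$. For such $s$, therefore, $Z_s$ identifies $(\mathbf I(s)\otimes\bar\pi)_{\OO(U)}$ with $I(s)$.

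For $|\mathrm{Re}\,s|<1$ put $A(s)=Z_{-s}\cM(s)\iota_s$. Then
\begin{equation}\label{fe}
A(s)Z_s=Z_{-s}\cM(s)
\end{equation}
for generic $s$, and hence for all $s$ in the strip. So $A(s):I(s)\to I(-s)$ is a holomorphic family of intertwining operators, and $A(-s)A(s)=C(s)$.

Every intertwining operator $I(\half)\to I(-\half)$ factors through the Langlands quotient. Let $v\in I_p^0$ and extend it to a flat section $v_s$. Then $A(s)v_s=(s-\half)v'_s$ with $v'_s$ holomorphic. Applying $A(-s)$ gives $A(-\half)v'_{1/2}=C'(\half)v$. By \eqref{fe} at $s=-\half$, the image of $A(-\half)$ lies in $Z_{1/2}(B\otimes\bar\pi)$. This proves (i).

By (D1), $I_p/Z_{1/2}(R_r\otimes\bar\pi)$ is a quotient of $(R_n\otimes\det\otimes\,\bar\pi)_{\OO(U)}$. In case (ii) this space is zero, because $\pi\otimes\det$ has no theta lift to $\Mp_{2n}$.
\end{proof}

\subsection{The local inner product}

For $x,y\in\cS(U^r)\otimes\pi$ put $[x,y]=\int_{\OO(U)}(x,hy)\,dh$. If $\Phi=\phi\otimes\overline{\phi'}$, then $f_\Phi(g,h)=((\omega(g)\phi)_U,\omega(h)\phi')$. So, for $\alpha$ in the $p$-component of $I^-(\sigma)$ and $\alpha'\in\pi$,
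\begin{equation}\label{zip}
\big\langle\alpha,Z_{1/2}(f_\Phi\otimes\overline{\alpha'})\big\rangle=\int_{K_p}\big[(\omega(k)\phi)_U\otimes\alpha(k),\ \phi'\otimes\alpha'\big]dk .
\end{equation}

\begin{lemma}\label{l_ip}
If $Z_{1/2}(R_r\otimes\bar\pi)\ne0$, then $\pi$ has a nonzero lift to $\Mp_{2r}$, and $[x,y]=c\,(\theta_p(x),\theta_p(y))$.
\end{lemma}
\begin{proof}
The form $[\,,]$ is nonzero by \eqref{zip}, and it factors through the big theta lift. It is positive semidefinite, by the argument of \cite[Thm.~A.5]{HLS}. Indeed, as $\pi$ is irreducible, every coinvariant is the class of a pure tensor $\phi'\otimes v$. The function $h\mapsto(\phi',\omega(h)\phi')$ is of positive type and is integrable against Harish-Chandra's function $\Xi$. So it acts positively in the regular representation, and hence in every tempered one.

The quotient of the big theta lift by the radical of $[\,,]$ is thus unitary and of finite length. It is semisimple, and by Howe duality it is the irreducible lift.
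\end{proof}

\section{The Global Theorem}

\subsection{Existence of higher Chow cycles}\label{ss_ex}

The space $\res(\Mot)$ is a submodule of the admissible module $I(\sigma)$. So it is determined by its annihilator in $I^-(\sigma)$. Let $\alpha$ be an element of this annihilator.

Suppose that $\delta$ is such that $Z_{1/2}(R_r\otimes\overline{\sigma_q^\delta})\ne0$ for all primes $q$. Lemma~\ref{l_ip}, Proposition~\ref{p_theta}(iii) and \eqref{zip} give
\begin{equation}\label{euler}
\cP(\alpha;\otimes\Phi_q,\otimes\alpha'_q)=c\,\Big\langle\alpha,\ \bigotimes_qZ_{1/2}\big(f_{\Phi_q}\otimes\overline{\alpha'_q}\big)\Big\rangle ,
\end{equation}
where the local maps are scaled so that unramified data give the spherical vector. The restriction to functions of parity $\delta$ is harmless. The projection to this parity is made by elements of $\OO(V)\times\OO(U)$, so it preserves $B$, and it does not change $Z_{1/2}$.

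Let $p$ be a prime with $I_p^0\ne0$. Take $\delta_q=\delta_q^+$ for $q\ne p$, and choose $\delta_p$ so that $\prod\delta_q=1$. By Proposition~\ref{p_loc}, formula \eqref{euler} applies. By Proposition~\ref{p_van}(ii), its left side vanishes whenever $f_{\Phi_p}\in B$. Using Proposition~\ref{p_loc} again, we see that $\alpha$ annihilates $I_p^0\otimes\bigotimes'_{q\ne p}I_q$. This proves Part (1).

Suppose that $\epsilon(\half,\sigma)=+1$ and $L(\half,\sigma)=0$. By Lemma~\ref{l_sign}, we may take $\delta=\delta^+$, and $\Theta_n(\delta)=0$ by Proposition~\ref{p_theta}(i). By Proposition~\ref{p_van}(i), the left side of \eqref{euler} vanishes identically. By Proposition~\ref{p_loc}(ii), $\alpha=0$. This proves Part (3).

\subsection{The case $L(\frac12,\sigma)\ne0$}

For Part (2), it remains to show that $\res$ is not onto, since $I^0(\sigma)$ is the unique maximal submodule of $I(\sigma)$.

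The root number is $+1$. Apply Proposition~\ref{p_theta}(i) to $\bar\sigma$ and $\delta^+$, and choose a cusp form $f=\vartheta_n(\phi',\overline{\alpha'})\ne0$. Choose $\phi\in\cS(V^n_{\A_f})$ with $\phi_U=\phi'$, and consider the closed $2n$-form
\[
\Omega=\int_{[\Sp_{2n}]}\theta(g;\varphi_n\otimes\phi)\,\overline{f(g)}\,dg .
\]
By the tower property, its constant term along $P$ is
\[
\alpha=\int_{[\Sp_{2n}]}\theta\big(g;(\varphi_n\otimes\phi)_U\big)\overline{f(g)}\,dg .
\]
A nonzero cuspidal theta lift of an irreducible cuspidal representation lifts back to that representation \cite{JS}. So the coefficients of $\alpha$ lie in $\sigma$. As $\sigma$ is cuspidal, the tower property shows that all other proper constant terms of $\Omega$ vanish.

By Lemma~\ref{l_bdry}, $\alpha$ is pulled back from $U_\R\times\mathbb H$ and has values in $\Lambda^n\otimes\Lambda^n$. By \eqref{ktypes}, it has values in $\cH$. Moreover $(\omega(a)\phi)_U=|a|^n\phi_U$ for $a\in\GL_1(\A_f)$. So $\alpha\in I^-(\sigma)$. By the last formula of \eqref{wedge}, the integral of $\alpha\wedge\overline{\alpha'}$ over $[\SO(U)]$ is $c\,(f,f)$. Hence $\alpha\ne0$.

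The truncated form $\Omega-\sum_{h_0}h_0^*(\rho(t)\alpha)$ is rapidly decreasing \cite[I.2.13]{MW}, and its differential is $-\gamma_{\alpha,1}$. So $\gamma_{\alpha,1}$ is zero in $H_c^{2n+1}(Y)$, and $\alpha$ annihilates the image of $\res$. The Theorem is proved.

\subsection{Hodge classes and boundary cycles}

We prove the Corollary. Only finitely many $\sigma'\in\Sigma$ have $I(\sigma')^K\ne0$, and we discard the others. All members of $\Sigma$ are tempered and have the same partial $L$-function. So they have the same order of vanishing at $\half$, and the same root number.

\begin{lemma}\label{l_bs}
The kernel of $\oplus\,\res_{\sigma'}:H^{2n+1}(Y_K)_\fm\to\bigoplus_{\sigma'\in\Sigma}I(\sigma')^K$ is $H^{2n+1}_!(Y_K)_\fm$.
\end{lemma}
\begin{proof}
We compute the $\fm$-part of the cohomology of the Borel--Serre boundary. The Satake eigenvalues of $\fm$ are $p^{\pm1/2}$ and $2n$ numbers of absolute value $1$. The cohomology of each boundary stratum is induced from that of a Levi subgroup with coefficients in $H^*(\mathfrak n)$. By Kostant's theorem, the normalized exponents of the centre are given by signed permutations of $(n+\frac12,\dots,\frac12)$.

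For a parabolic subgroup that stabilizes an isotropic plane, two Satake eigenvalues therefore have a product of absolute value $p^j$, with $j$ a nonzero integer. Such strata do not contribute to $\fm$.

For $P$, the group $\GL_1$ acts on the part with coefficients in $\Lambda^jU^*$ by the product of $|\cdot|^{j-n-1/2}$ and a character of finite order. To obtain $\fm$, this character must be trivial, $j$ must be $n$ or $n+1$, and the eigenvalues on $\SO(U)$ must be those of $\sigma$. These eigenvalues are tempered. So they occur neither in the residual spectrum of $\SO(U)$ nor in its boundary cohomology, whose exponents are nonzero.

The only irreducible unitary representation of $\SO(2n,1)$ with cohomology in $\Lambda^nU^*\cong\Lambda^{n+1}U^*$ is $\sigma_\infty$, and the cohomology is in degree $n$ \cite{VZ}. Hence the $\fm$-part of the boundary cohomology is $\bigoplus I^-(\sigma')^K$ in degree $2n$. By Poincar\'e duality it is $\bigoplus I(\sigma')^K$ in degree $2n+1$, and the restriction map is $\oplus\,\res_{\sigma'}$.
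\end{proof}

The argument of Section~\ref{ss_ex} applies to all $\sigma'$ at once. Indeed, suppose that $\sum_{\sigma'}\alpha_{\sigma'}$ annihilates the image of $\Mot$. Apply the proof of Proposition~\ref{p_van} to $\sum\gamma_{\alpha_{\sigma'},s}$, with $\beta$ in the lift of one $\sigma'$. By Howe duality, $\beta$ is orthogonal to the lifts of the others. So the conclusion of Proposition~\ref{p_van} holds for each $\alpha_{\sigma'}$.

Thus the image of $\Mot_\fm$ contains $\bigoplus I^0(\sigma')^K$. When the root number is $+1$, it equals the image of $H^{2n+1}(Y_K)_\fm$. Now $\Mot_\fm\subset\Hdg_\fm$, and $\Hdg\cap H^{2n+1}_!=0$ because interior cohomology is pure of weight $2n+1$. The assertions on Hodge classes follow from Lemma~\ref{l_bs}.

Finally, the boundary map $H^{2n+1}(Y_K)\to H_{2n}(\Delta)$ kills interior classes. It sends the class of $\sum(Z_i,f_i)$ to the class of $\pm\sum\mathrm{div}_{\overline Z_i}f_i$. This cycle is supported on $\Delta$ and is rationally equivalent to zero on $\overline Y_K$. The Corollary is proved.

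\begin{remark}
Suppose that $n=1$ and $U$ is anisotropic. One can choose $\overline Y_K$ so that $\Delta$ is a normal crossings union of smooth toric surfaces, and then $\CH_1(\Delta)_\C$ injects into $H_2(\Delta)$. For root number $+1$, every $1$-cycle on $\Delta$ whose class comes from $H^3(Y_K)_\fm$ is therefore itself zero in $\CH_1(\overline Y_K)_\C$.
\end{remark}

\begin{remark}
A quadratic Hecke character $\chi$, composed with the spinor norm, is a locally constant function on $Y$. Multiplication by it preserves $\Mot$. So the Theorem also holds for $\Ind(\chi|\cdot|^{1/2}\boxtimes\sigma_f)$, with $L(s,\sigma\otimes\chi)$ in place of $L(s,\sigma)$. For $n=1$ these modules correspond to the twisted Saito--Kurokawa packets of \cite{Q}. Characters of higher order are not covered by our method.
\end{remark}

\begin{thebibliography}{YZZ}
\bibitem[AB]{AB} J. Adams and D. Barbasch, \emph{Genuine representations of the metaplectic group}, Compositio Math. 113 (1998).
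\bibitem[Be]{Be} A. Beilinson, \emph{Notes on absolute Hodge cohomology}, Contemp. Math. 55 (1986).
\bibitem[Bor]{Bor} R. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998).
\bibitem[Bo]{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie Groups, Progr. Math. 14 (1981).
\bibitem[BC]{BC} A. Borel and W. Casselman, \emph{$L^2$-cohomology of locally symmetric manifolds of finite volume}, Duke Math. J. 50 (1983).
\bibitem[BF]{BF} J. Bruinier and J. Funke, \emph{On two geometric theta lifts}, Duke Math. J. 125 (2004).
\bibitem[BW]{BW} J. Bruinier and M. Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi 3 (2015).
\bibitem[Fa]{Fa} G. Faltings, \emph{Arithmetic Eisenstein classes on the Siegel space: some computations}, Progr. Math. 239 (2005).
\bibitem[FM]{FM} J. Funke and J. Millson, \emph{Boundary behaviour of special cohomology classes arising from the Weil representation}, J. Inst. Math. Jussieu 12 (2013).
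\bibitem[GQT]{GQT} W. T. Gan, Y. Qiu and S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014).
\bibitem[GSa]{GSa} W. T. Gan and G. Savin, \emph{Representations of metaplectic groups I}, Compositio Math. 148 (2012).
\bibitem[GT]{GT} W. T. Gan and S. Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. 29 (2016).
\bibitem[Ga]{Ga} L. Garcia, \emph{Regularized theta lifts and $(1,1)$-currents on GSpin Shimura varieties}, arXiv:1409.7353.
\bibitem[GSo]{GSo} H. Gillet and C. Soul\'e, \emph{Arithmetic intersection theory}, Publ. Math. IH\'ES 72 (1990).
\bibitem[Ha]{Ha} G. Harder, \emph{Eisensteinkohomologie und die Konstruktion gemischter Motive}, Lecture Notes in Math. 1562 (1993).
\bibitem[HLS]{HLS} M. Harris, J.-S. Li and B. Sun, \emph{Theta correspondences for close unitary groups}, in Arithmetic Geometry and Automorphic Forms, Adv. Lect. Math. 19 (2011).
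\bibitem[Ho]{Ho} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).
\bibitem[Ja]{Ja} U. Jannsen, \emph{Mixed Motives and Algebraic K-Theory}, Lecture Notes in Math. 1400 (1990).
\bibitem[JS]{JS} D. Jiang and D. Soudry, \emph{On the genericity of cuspidal automorphic forms of $\SO(2n+1)$, II}, Compositio Math. 143 (2007).
\bibitem[Ku]{Ku} S. Kudla, \emph{Special cycles and derivatives of Eisenstein series}, in Heegner Points and Rankin $L$-Series, MSRI Publ. 49 (2004).
\bibitem[KM]{KM} S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).
\bibitem[Le]{Le} F. Lemma, \emph{On higher regulators of Siegel threefolds II: the connection to the special value}, arXiv:1409.8391.
\bibitem[Lo]{Lo} E. Looijenga, \emph{$L^2$-cohomology of locally symmetric varieties}, Compositio Math. 67 (1988).
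\bibitem[Ma1]{Ma1} S. Ma, \emph{Rational equivalence of cusps}, Ann. K-Theory 5 (2020).
\bibitem[Ma2]{Ma2} S. Ma, \emph{Borcherds products approximating Gersten complex}, arXiv:2601.13643.
\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral Decomposition and Eisenstein Series}, Cambridge Tracts in Math. 113 (1995).
\bibitem[Q]{Q} Y. Qiu, \emph{The Bessel period functional on $\SO_5$: the nontempered case}, arXiv preprint (2013).
\bibitem[Ra]{Ra} S. Rallis, \emph{On the Howe duality conjecture}, Compositio Math. 51 (1984).
\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with nonzero cohomology}, Compositio Math. 53 (1984).
\bibitem[Ya]{Ya} S. Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014).
\bibitem[YZZ]{YZZ} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Kohnen--Zagier theorem over totally real fields}, Compositio Math. 145 (2009).
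\end{thebibliography}

\end{document}
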